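\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ST}{\mu_{\mathrm{ST}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\title{Zeros of Hecke cusp forms high in the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ghosh and Sarnak conjectured that almost all zeros of a Hecke cusp form of weight $k$ above height $\sqrt{k\log k}$ lie on two vertical geodesics, one half on each.
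We prove this unconditionally for all but $o(k)$ of the eigenforms of each large weight.
Previously only a positive proportion of these zeros was known to be real.
We also show that the phenomenon ends at height $\sqrt{k}(\log\log k)^{1/4}$, and we compute the proportion of real zeros throughout the transition.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Zeros of Hecke cusp forms}
Let $k$ be a large even integer, and let $H_k$ be the set of normalized Hecke cusp forms of weight $k$ for $\mathrm{SL}(2,\ZZ)$, so that $|H_k|=\frac{k}{12}+O(1)$.
We write the Fourier expansion of $f\in H_k$ as
$$
f(z)=\sum_{n\geq 1}\lambda_f(n)\,n^{(k-1)/2}e^{2\pi i nz},\qquad \lambda_f(1)=1 .
$$
The eigenvalues $\lambda_f(n)$ are real and multiplicative, and by Deligne's theorem $|\lambda_f(n)|$ is at most the number of divisors of $n$.
In particular $f$ is real on the two geodesics $\Re z=0$ and $\Re z=\frac12$.
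As in \cite{GS}, a zero on one of them is called \emph{real}.

For $Y>1$ we consider the Siegel set
$$
\mathcal F_Y=\left\{x+iy \;:\; -\tfrac12<x\leq\tfrac12,\ y\geq Y\right\}.
$$
Let $N_f(Y)$ be the number of zeros of $f$ in $\mathcal F_Y$, and let $N_f(Y;x)$ be the number of those with real part $x$.
Both are counted with multiplicity.

By the work of Rudnick \cite{Rud} and of Holowinsky and Soundararajan \cite{HS}, the zeros of $f\in H_k$ become equidistributed on the modular surface as $k\to\infty$.
Ghosh and Sarnak \cite{GS} found that the picture changes in Siegel sets which shrink with $k$.
They showed that $N_f(Y)\asymp k/Y$ for $\sqrt{k\log k}\ll Y<k/100$, and they conjectured that in this range
\begin{equation}\label{eq-conj}
N_f(Y;0)\sim N_f\left(Y;\tfrac12\right)\sim\tfrac12 N_f(Y)
\end{equation}
(see \cite[(7)]{GS} and \cite[\S1.2]{LMR}).
Here one lets $k/Y\to\infty$, since otherwise only boundedly many zeros are being counted.

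Towards \eqref{eq-conj}, it was proved in \cite{GS} that every $f$ has $\gg (k/Y)^{1/2-1/40-\varepsilon}$ real zeros in $\mathcal F_Y$.
In \cite{Mat} Matom\"aki removed the term $1/40$.
In \cite{LMR} Lester, Matom\"aki and Radziwi{\l\l} obtained $(k/Y)^{1-\varepsilon}$ for $Y<k^{1-\delta}$ under the Lindel\"of hypothesis.
They also proved that, outside a set of $\varepsilon|H_k|$ forms, each of the two geodesics carries a proportion at least $c(\varepsilon)>0$ of the zeros in $\mathcal F_Y$.
In \cite{Jaa} J\"a\"asaari considered the analogous problem in half-integral weight.

\subsection{Main results}
Our first theorem establishes \eqref{eq-conj} for almost all forms.
There is no average over the weight or the height.
Throughout, $\psi=\psi(k)$ is any function tending to infinity.

\begin{theorem}\label{thm-gs}
For all but $o(k)$ forms $f\in H_k$, and uniformly for $\sqrt{k\log k}\leq Y\leq k/\psi$, we have
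$$
N_f(Y)\sim\frac{k}{4\pi Y},\qquad N_f(Y;0)\sim N_f\left(Y;\tfrac12\right)\sim\frac{k}{8\pi Y}.
$$
Moreover, all but $o(k/Y)$ of the zeros of $f$ in $\mathcal F_Y$ are simple.
\end{theorem}

\begin{remark}
The exceptional set does not depend on $Y$.
The conjecture as posed allows no exceptional forms, and we do not prove that stronger statement.
As explained in \cite[\S1.2]{LMR}, a result for every form meets the problem of excluding that $\lambda_f(p)$ vanishes, or nearly vanishes, at the small primes.
\end{remark}

The next theorem determines how far down \eqref{eq-conj} persists.
Let $(g_\nu)_{\nu\in\ZZ}$ be independent standard Gaussians.
For $\tau>0$, let $\theta(\tau)$ be the probability that the upper convex hull of the points
\begin{equation}\label{eq-points}
\left(\nu,\ g_\nu-\tfrac12\tau\nu^2\right),\qquad \nu\in\ZZ,
\end{equation}
has a vertex at $\nu=0$.
Put
$$
\Theta(t)=\int_0^1\theta(t/u^2)\,du,\qquad
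\sigma=\sqrt{\left(\frac12+\frac{\pi^2}{12}\right)\log\log k}.
$$
The function $\Theta$ is continuous and non-decreasing, takes values in $(0,1)$, and tends to $0$ as $t\to0$ and to $1$ as $t\to\infty$ (Lemma \ref{lem-hull}).

\begin{theorem}\label{thm-transition}
Fix $c>0$.
For all but $o(k)$ forms $f\in H_k$, and uniformly for
$$
c\sqrt{k}\,(\log\log k)^{1/4}\leq Y\leq k/\psi,
$$
we have
$$
N_f(Y)\sim\frac{k}{4\pi Y},\qquad
N_f(Y;0)\sim N_f\left(Y;\tfrac12\right)\sim\Theta\left(\frac{8\pi^2Y^2}{k\sigma}\right)\frac{k}{8\pi Y},
$$
and all but $o(k/Y)$ of the zeros of $f$ in $\mathcal F_Y$ are simple.
\end{theorem}

\begin{remark}
Theorem \ref{thm-transition} contains Theorem \ref{thm-gs}.
In its range, \eqref{eq-conj} holds for almost all forms if and only if $Y/\big(\sqrt k(\log\log k)^{1/4}\big)\to\infty$.
The model with independent coefficients in \cite{GS} places the transition at height $\sqrt k$.
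The additional factor comes from multiplicativity, which makes $\log|\lambda_f(n)|$ fluctuate on the scale $\sigma$.
\end{remark}

The equal split between the two geodesics rests on the following result.

\begin{theorem}\label{thm-signs}
Fix an integer $h\geq1$.
For all but $o(k)$ forms $f\in H_k$, and uniformly for $\psi\leq L\leq\sqrt k$, we have
$$
\sum_{n\leq L}\sgn\big(\lambda_f(n)\lambda_f(n+h)\big)=o(L).
$$
\end{theorem}

\begin{remark}
Two-point correlations of multiplicative functions were treated with logarithmic weights by Tao \cite{Tao} and by Helfgott and Radziwi{\l\l} \cite{HR}, and without weights in the recent preprint \cite{OAI}.
We do not use these results.
Our function changes with $k$, and Theorem \ref{thm-transition} requires the signs to remain uncorrelated after conditioning on the sizes of nearby eigenvalues.
We give a direct argument based on the average over $H_k$.
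\end{remark}

\section{Notations and preliminaries}

\subsection{Notations}
All limits are taken as $k\to\infty$.
Implied constants may depend on parameters that have been declared fixed, but never on $f$ or $k$.
The letters $p,p'$ denote primes.
We usually drop $f$ from the notation, and we write
$$
\kappa=\frac{k-1}{2},\qquad \ell=\log\log k,\qquad c(n)=\lambda(n)n^{\kappa},\qquad s(n)=\sgn\lambda(n).
$$
Here $\sgn 0=0$, and $\lambda(n)=c(n)=0$ for $n\leq0$.

A property holds for \emph{almost all} $f$ if it fails for $o(k)$ forms in $H_k$.
We will establish countably many properties of this kind.
By a diagonal argument there are subsets of $H_k$, with complements of size $o(k)$, on which each of these properties holds once $k$ is large.
We call the forms in these subsets \emph{typical}.
Estimates for typical forms are uniform in $f$.

Let $d\ST=\frac1{2\pi}\sqrt{4-x^2}\,dx$ be the Sato--Tate measure on $[-2,2]$.
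The polynomials $\chi_m$ defined by $\chi_m(2\cos\phi)=\sin((m+1)\phi)/\sin\phi$ are orthonormal for $\ST$, and $\lambda(p^m)=\chi_m(\lambda(p))$.

\subsection{Averages over eigenforms}
Let $\PP$ be the probability measure on $H_k$ which gives $f$ a mass proportional to $1/L(1,\sym^2f)$, and let $\EE$ be its expectation.
The Petersson formula \cite[Corollary 2.2]{ILS} gives, for all $n\geq1$,
\begin{equation}\label{eq-petersson}
\EE\,\lambda(n)=\one_{n=1}+O_\varepsilon\big(n^{1/4+\varepsilon}k^{-5/6}\big).
\end{equation}
For $n\leq k$ the error is $O(k^{-1/2})$.
The mass of $f$ is $\asymp 1/(kL(1,\sym^2f))$, and $\EE\,L(1,\sym^2f)^2\ll1$ by \cite[\S6]{LW}.
The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq-count}
|\mathcal S|\ll k\,\PP(\mathcal S)^{1/2}\qquad\text{for every }\mathcal S\subset H_k .
\end{equation}
Hence an event of probability $1-o(1)$ holds for almost all $f$.

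We also use the following results.
\begin{enumerate}
\item[(A)] For $f\in H_k$ and $m\geq1$, the lift $\sym^mf$ is a unitary cuspidal automorphic representation of $\mathrm{GL}_{m+1}$ over $\mathbb Q$ (Newton and Thorne \cite{NT}).
It is unramified at all primes, its analytic conductor is $k^{O_m(1)}$, and its $p$-th coefficient is $\lambda_f(p^m)$.
\item[(B)] For fixed $m$ there is a constant $C$ such that
$$
\sum_{\pi}\Big|\sum_{n\leq N}a_n\lambda_\pi(n)\Big|^2\ll_\varepsilon (NQ)^\varepsilon\,(N+Q^C)\sum_{n\leq N}|a_n|^2,
$$
where $\pi$ runs over the cuspidal representations of $\mathrm{GL}_{m+1}$ with trivial central character, level one and analytic conductor at most $Q$ (Thorner and Zaman \cite[Theorem 1.1 and the remark after it]{TZ}).
\item[(C)] For a fixed $f$, the numbers $\lambda_f(p)$ are equidistributed for $\ST$ \cite{BGHT}.
If $f,g\in H_k$ satisfy $\lambda_f(p)^2=\lambda_g(p)^2$ on a set of primes of density one, then they are twists of each other (Ramakrishnan \cite{Ram}), and so $f=g$ because the level is one.
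\end{enumerate}

\subsection{Main lemma}
Let $z_1,z_2,\dots$ be the zeros of $f$ with $-\frac12<\Re z\leq\frac12$, listed with multiplicity by non-increasing imaginary part.
Let $n,j\geq1$ satisfy $c(n)c(n+j)\neq0$.
The $n$-th and $(n+j)$-th terms of the Fourier expansion have the same modulus at the height
$$
y_0=\frac1{2\pi j}\log\left|\frac{c(n+j)}{c(n)}\right| .
$$
We call $[n,n+j]$ an \emph{isolated edge} if $y_0>1$ and
\begin{equation}\label{eq-isolated}
\sum_{\nu\neq0,j}\left|\frac{c(n+\nu)}{c(n)}\right|e^{-2\pi\nu y_0+|\nu|}\leq\frac12 .
\end{equation}
In this case all other points $(m,\log|c(m)|)$ lie strictly below the line through those with $m=n$ and $m=n+j$.
Thus isolated edges are edges of the Newton polygon of $f$, and distinct ones have disjoint interiors.

\begin{lemma}\label{lem-main}
Let $[n,n+j]$ be an isolated edge, and put $\xi=s(n)s(n+j)$.
Then $z_n,\dots,z_{n+j-1}$ are simple zeros with $|\Im z-y_0|<1$.
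Exactly $\frac12(1-\xi)$ of them have real part $0$, and exactly $\frac12(1-(-1)^j\xi)$ have real part $\frac12$.
\end{lemma}

This is a form of the classical Newton polygon principle.
Heights at which a single term dominates were used in \cite{GS}.
We close our contours along lines on which the two leading terms have equal arguments, as Kimmel does for Poincar\'e series in \cite[\S5]{Kim}.

\begin{proof}
Put $w=e^{2\pi iz+2\pi y_0}$.
By \eqref{eq-isolated},
$$
f(z)=c(n)e^{-2\pi ny_0}\,w^n\big(1+\xi w^j+E(w)\big),
$$
where $|E(w)|\leq\frac12$ for $e^{-1}\leq|w|\leq e$.
On the circle $|w|=e^{-1/j}$ we have $|\xi w^j+E(w)|<1$, so $f$ has $n$ zeros inside it as a function of $w$.
One of them is the simple zero at the cusp.
Hence exactly $n-1$ of the $z_m$ have imaginary part at least $y_0+\frac1{2\pi j}$.

Modulo $1$, the function $1+\xi w^j$ has $j$ zeros $x_0+iy_0$, and each has $x_0\in\frac1{2j}\ZZ$.
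The rectangles
$$
|x-x_0|\leq\frac1{2j},\qquad |y-y_0|\leq\frac1{2\pi j}
$$
tile a horizontal strip.
On their vertical sides $\xi w^j>0$, and on their horizontal sides $|w^j|=e^{\pm1}$.
So $|1+\xi w^j|\geq1-e^{-1}>\frac12$ on every side.
By Rouch\'e's theorem each rectangle contains exactly one zero of $f$, which lies in its interior.
These are the zeros $z_n,\dots,z_{n+j-1}$.

If $x_0\in\frac12\ZZ$, the reflection in the line $x=x_0$ preserves both the rectangle and the zeros of $f$, so the zero lies on that line.
Otherwise the interior of the rectangle misses all the lines $x\in\frac12\ZZ$.
Finally, $x_0=0$ occurs precisely when $\xi=-1$, and $x_0=\frac12$ occurs precisely when $(-1)^j\xi=-1$.
\end{proof}

\section{Sizes of the eigenvalues}

Put $Z=k^{1/\ell^4}$ and $\beta(p)=\log\max(|\lambda(p)|,\ell^{-2})$, so that $|\beta(p)|\leq2\log\ell$.
We define
$$
\mu=\sum_{p\leq Z}\frac{\beta(p)}p,\qquad
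A(n)=\frac1\sigma\sum_{p\leq Z}\beta(p)\Big(\one_{p\mid n}-\frac1p\Big),\qquad
G(n)=\frac{\log|\lambda(n)|-\mu}{\sigma},
$$
where $G(n)=-\infty$ if $\lambda(n)=0$.

\begin{proposition}\label{prop-size}
The following hold for typical $f$.
\begin{enumerate}
\item[(a)] Uniformly for $L\leq k$, all but $o(L)$ positive integers $n\leq L$ satisfy $|\lambda(n)|\geq e^{-\log^2k}$.
\item[(b)] Fix $J$, and choose $n$ uniformly from any interval of length at least $k^{1/5}$.
Then the joint moments of $(A(n+\nu))_{|\nu|\leq J}$ tend to those of $(g_\nu)_{|\nu|\leq J}$.
\item[(c)] Choose $n$ uniformly from $[1,L]$, where $k^{1/5}\leq L\leq k$.
Then $G(n)-A(n)\to0$ in probability, and the mean of $\max(G(n),0)^2$ is $O(1)$.
\end{enumerate}
\end{proposition}

\subsection{Sketch of proof}
The main point is that few integers have a prime factor $p$ for which $\lambda(p)$ is very close to $0$.
For a given $p$, a trace formula bounds the probability of this event only by about $\log p/\log k$.
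Summed with the weight $1/p$ this gives $O(1)$, which leads to the positive proportion in \cite{LMR}.
We need $o(1)$, and so we treat the primes $p>k^\eta$ separately.
There we average over $p$ as well, applying the large sieve for symmetric powers to a high power of a sum over primes.
This is Linnik's device, used for automorphic families by Duke and Kowalski \cite{DK}.

What remains is a moment computation of Erd\H{o}s--Kac type.
The variance $\sigma^2$ is the one found for a fixed form by Luca, Radziwi{\l\l} and Shparlinski \cite{LRS}.

\subsection{Proof of Proposition \ref{prop-size}}

\begin{lemma}\label{lem-large}
Fix $0<\eta\leq\frac14$ and a continuous function $F$ on $[-2,2]$.
Then
$$
\frac1{|H_k|}\sum_{f\in H_k}\ \sum_{k^\eta<p\leq k}\frac{F(\lambda_f(p))}p\longrightarrow\log(1/\eta)\int F\,d\ST .
$$
\end{lemma}

\begin{proof}
By Mertens' theorem and uniform approximation, it suffices to treat $F=\chi_m$ for a fixed $m\geq1$.

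We first check that $f\mapsto\sym^mf$ is injective on $H_k$.
Suppose that $\sym^mf\cong\sym^mg$, and write $\lambda_f(p)=\alpha+\alpha^{-1}$ and $\lambda_g(p)=\alpha'+\alpha'^{-1}$.
If $\alpha$ is a root of unity then its order is bounded in terms of $f$, because $\lambda_f(p)^2$ lies in the coefficient field of $f$.
By (C), such primes have density zero.
At any other prime, comparing ratios of Satake parameters gives
$$
\{\alpha^{2a}:|a|\leq m\}=\{\alpha'^{\,2a}:|a|\leq m\}.
$$
Thus $\alpha'^2$ is a power of $\alpha^2$, and the exponent must be $\pm1$.
So $\lambda_f(p)^2=\lambda_g(p)^2$ on a set of density one, and $f=g$ by (C).

Now let $k^\eta\leq P<P'\leq\min(2P,k)$ and $V_f=\sum_{P<p\leq P'}\lambda_f(p^m)/p$.
For a fixed integer $r$ we have
$$
V_f^r=r!\sum_n\frac{\lambda_{\sym^mf}(n)}n+O(1/P),
$$
where $n$ runs over the products of $r$ distinct primes from $(P,P']$.
Let $Q=k^{O(1)}$ bound the conductors in (A), and fix $r$ with $k^{\eta r}\geq Q^C$.
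We apply (B) with $N=(2P)^r$.
Since $\sum_n n^{-2}\ll P^{-r}$, this gives
$$
\sum_{f\in H_k}|V_f|^{2r}\ll k^{1/2}+k/P^2\ll k^{1-2\eta}.
$$
The average of $|V_f|$ is therefore $O(k^{-\eta/r})$.
Summing over $O(\log k)$ dyadic ranges proves the lemma.
\end{proof}

We say that a prime power $p^a\leq k$ is \emph{bad} for $f$ if $|\lambda(p^a)|<\ell^{-2}$.

\begin{lemma}\label{lem-bad}
For almost all $f$ we have
$$
\sum_{p^a\ \mathrm{bad}}\frac1{p^a}=o(1),\qquad\sum_{p\leq Z}\frac{\beta(p)^2}p\sim\sigma^2 .
$$
\end{lemma}

\begin{proof}
For a fixed $p$, the law of $\lambda(p)$ under $\PP$ tends to $\ST$ by \eqref{eq-petersson}.
So every fixed prime power is bad with probability $o(1)$.
By dominated convergence, the terms with $a\geq2$ contribute $o(1)$ to the expectation of the first sum.

Fix $0<\eta\leq\frac14$.
For $p\leq k^\eta$, let $M$ be the integer part of $\min\big(\ell^2,\frac{\log k}{2\log p}\big)$, and define
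$$
F(2\sin\phi)=\left(\frac{\sin M\phi}{M\sin\phi}\right)^2 .
$$
Then $F$ is a polynomial of degree less than $2M$, with $0\leq F\leq1$ on $[-2,2]$ and $\int F\,d\ST\leq2/M$.
Also $F(x)\gg1$ for $|x|\leq\ell^{-2}$.
Expanding $F$ in the $\chi_m$ and using \eqref{eq-petersson}, we get
$$
\PP(p\text{ is bad})\ll\frac1M+Mk^{-1/2}\ll\frac1{\ell^2}+\frac{\log p}{\log k}.
$$
Hence the primes $p\leq k^\eta$ contribute $O(\eta)+o(1)$ to the expectation, with an absolute implied constant.
By \eqref{eq-count}, for large $k$ their contribution exceeds $\eta^{1/2}$ for only $O(\eta^{1/4}k)$ forms.
The primes $p>k^\eta$ contribute $o(1)$ on average over $H_k$, as we see by applying Lemma \ref{lem-large} to bump functions with shrinking support around $0$.
Since $\eta$ is arbitrary, the first assertion follows.

For the second, the expansion $\log|2\cos\phi|=\sum_{m\geq1}(-1)^{m-1}\cos(2m\phi)/m$ gives
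$$
\int\log^2|x|\,d\ST=\frac12\sum_{m\geq1}\frac1{m^2}+\frac12\sum_{m\geq1}\frac1{m(m+1)}=\frac{\pi^2}{12}+\frac12 .
$$
The function $\log^2\max(|x|,\ell^{-2})$ has Lipschitz constant $O(\ell^2\log\ell)$.
By Jackson's theorem it is uniformly within $o(1)$ of a polynomial $\sum_{m\leq\ell^3}a_m\chi_m$.
This polynomial and all the $a_m$ are $O(\log^2\ell)$, and $a_0\to\frac{\pi^2}{12}+\frac12$.
Since $Z^{2\ell^3}\leq k$, we may apply \eqref{eq-petersson} to pairs of distinct primes, and we obtain
$$
\EE\,\Big|\sum_{p\leq Z}\frac1p\sum_{1\leq m\leq\ell^3}a_m\lambda(p^m)\Big|^2\ll\big(1+\ell^8k^{-1/2}\big)\log^4\ell=o(\ell^2).
$$
As $\sum_{p\leq Z}1/p\sim\ell$, the second assertion follows from Chebyshev's inequality and \eqref{eq-count}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-size}]
By Lemma \ref{lem-bad}, all but $o(L)$ integers $n\leq L$ are divisible by no bad prime power.
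Such an $n$ has at most $2\log k$ prime factors, so $|\lambda(n)|\geq\ell^{-4\log k}$.
This proves (a).

For (b), we note that $Z=k^{o(1)}$.
Expanding the definition of $A$ therefore shows that
\begin{equation}\label{eq-expand}
\parbox{0.82\textwidth}{a fixed monomial in the $A(n+\nu)$ is a linear combination of indicators of residue classes with moduli $k^{o(1)}$, and the absolute values of the coefficients sum to at most $k^{o(1)}$.}
\end{equation}
So its mean over the interval differs by $o(1)$ from its mean over a full period.
Over a full period, $(A(n+\nu))_{|\nu|\leq J}$ is a sum of independent centered vectors indexed by the primes $p\leq Z$.
The variances tend to $1$ by Lemma \ref{lem-bad}.
For $\nu\neq\nu'$ the covariance is
$$
\frac1{\sigma^2}\sum_{p\leq Z}\beta(p)^2\Big(\frac{\one_{p\mid\nu-\nu'}}p-\frac1{p^2}\Big)\ll\frac{\log^2\ell}{\ell}.
$$
A joint cumulant of order $a\geq3$ is $\ll\sigma^{-a}\sum_{p\leq Z}|\beta(p)|^a/p\ll(\sigma^{-1}\log\ell)^{a-2}$.
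Both bounds tend to $0$, and (b) follows.

For (c), let $\mathcal Q$ consist of the primes in $(Z,k]$ and the prime powers $p^a$ with $a\geq2$.
Let $R(n)$ be the number of divisors of $n$ in $\mathcal Q$.
Then
$$
\frac1L\sum_{n\leq L}R(n)^2\leq\sum_{q,q'\in\mathcal Q}\frac1{\operatorname{lcm}(q,q')}\ll\log^2\ell .
$$
Comparing the contributions of each prime power exactly dividing $n$, we find that
$$
G(n)\leq A(n)+5\sigma^{-1}R(n)\log\ell\qquad(1\leq n\leq k).
$$
In the same way $G(n)\geq A(n)-5\sigma^{-1}R(n)\log\ell$ if no bad prime power divides $n$.
The error term has mean square $O(\ell^{-1}\log^4\ell)$.
Together with (b) and Lemma \ref{lem-bad}, this proves (c).
\end{proof}

\section{Signs of the eigenvalues}

In this section we prove Theorem \ref{thm-signs} together with the following refinement.

\begin{proposition}\label{prop-limit}
Fix $h,J\geq1$.
Let $f$ be typical, let $k^{1/4}\leq L\leq\sqrt k$, and choose $n$ uniformly from $[1,L]$.
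Then
$$
\Big(n/L,\ \big(G(n+\nu)\big)_{|\nu|\leq J},\ s(n)s(n+h)\Big)
$$
converges in distribution to $\big(U,(g_\nu)_{|\nu|\leq J},\xi\big)$, where $U$ is uniform on $[0,1]$, $\xi$ is uniform on $\{\pm1\}$, and all the components are independent.
\end{proposition}

\subsection{Sketch of proof}
We cannot average $s(n)s(n+h)$ over $f$ directly.
A polynomial approximation to the sign at a large prime involves eigenvalues far outside the range in which \eqref{eq-petersson} is useful.
Instead we write $n=pm$ and $n+h=p'm'$, where $p,p'$ are small powers of $n$.
As in K\'atai's criterion \cite{Kat}, a second moment argument reduces the problem to sums
$$
\sum_{p'm'-pm=h}\lambda(p)\lambda(p')\,s(m)s(m').
$$
We then regard $s(m)$ and $s(m')$ as arbitrary vectors, and bound the norm of the matrix that remains.
A high trace of this matrix is a polynomial in the $\lambda(p)$, so it can be averaged using \eqref{eq-petersson}.
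This leads to a count of closed walks, as in the work of Helfgott and Radziwi{\l\l} \cite{HR} on a different graph.
Our walks have bounded length, which makes the count elementary.

\subsection{Proof of Theorem \ref{thm-signs} and Proposition \ref{prop-limit}}
Fix $h\geq1$ and a positive multiple $\gamma$ of $100$.
For $2\leq X\leq\sqrt k$ we put
$$
P=X^{1/\gamma},\qquad D=P^{1/1000},\qquad\delta=\frac1{105\gamma},
$$
and we let $\mathcal P$ be the set of primes in $(P,PD]$.
Given a set of integers $\mathcal N\subset(X,2X]$, we define a matrix $M=M_f$ by
$$
M(m,m')=\sum_{\substack{p,p'\in\mathcal P\\ p'm'-pm=h,\ pm\in\mathcal N}}\lambda(p)\lambda(p').
$$

\begin{lemma}\label{lem-norm}
If $\mathcal N$ does not depend on $f$, then the operator norm of $M$ satisfies
$$
\PP\big(\|M\|>PX^{-\delta}\big)\ll X^{-1/50}.
$$
The implied constant depends only on $h$ and $\gamma$.
\end{lemma}

\begin{proof}
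We may assume that $X$ is large, so that $P>h$ and the non-zero entries of $M$ have both indices in $[X/(PD),3X/P]$.
Put
$$
r=2.1\,\gamma,\qquad b=0.49\,\gamma .
$$
These are integers, and $r$ is even.
We have $\|M\|^r\leq\tr\big((MM^{\mathsf T})^{r/2}\big)$.
This trace is a sum over certain closed walks $m_0,m_1,\dots,m_r=m_0$ in the above interval.
The $i$-th step is labelled by primes $p_i,p_i'\in\mathcal P$ with
\begin{equation}\label{eq-step}
p_i'm_i=p_im_{i-1}+(-1)^{i-1}h ,
\end{equation}
and the walk has weight $\prod_i\lambda(p_i)\lambda(p_i')$.
Note that $p_i\neq p_i'$, since $P>h$.

Call a walk \emph{even} if every prime occurs an even number of times among its $2r$ labels.
By the Hecke relations, the weight of a walk is a sum of $O(1)$ terms $\lambda(n)$ with $n\leq(PD)^{2r}=X^{4.2042}$, and $n=1$ occurs only for even walks.
Since $k\geq X^2$, the error in \eqref{eq-petersson} is $O(X^{-0.61})$ for these $n$.
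Hence
\begin{equation}\label{eq-trace}
\EE\|M\|^r\ll\#\{\text{even closed walks}\}+X^{-0.61}\,\#\{\text{closed walks}\}.
\end{equation}

\emph{Counting steps.}
Suppose that $m_{i-1}$ is known.
If $p_i$ is also known, then $p_i'$ is a prime factor larger than $P$ of a non-zero integer of size $O(XD)$, so there are $O(1)$ choices for the step.
If instead $p_i'$ is known, then \eqref{eq-step} determines $p_i$ modulo $p_i'$, because $p_i'\nmid h$.
This leaves $O(D)$ choices.

We will build walks one step at a time, keeping a list of $O(1)$ known primes which includes all labels met so far.
A step is \emph{free} if neither of its labels is on the list.
By the above, there are $O(PD)$ choices for a free step and $O(D)$ choices for any other step.
The positions of the free steps can be specified in $O(1)$ ways.

\emph{Even walks.}
An even walk involves at most $r$ distinct primes, and every free step introduces two of them.
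So there are at most $r/2$ free steps, and
\begin{equation}\label{eq-even}
\#\{\text{even closed walks}\}\ll XD^rP^{r/2}=X^{2.0521}.
\end{equation}

\emph{All walks.}
Consider the first $b$ steps and the last $b$ steps, which form two disjoint blocks.
The \emph{defect} of a block is $2b$ minus the number of distinct primes among its labels.
Let the two defects be $d_1\geq d_2$.
At the cost of a bounded factor we may fix $d_1$ and $d_2$, and also which block has which defect.
We traverse the closed walk cyclically so that the block of defect $d_2$ comes last.

The block of defect $d_1$ has at most $b-d_1/2$ free steps.
Hence the starting vertex and the first $r-b$ steps of the traversal can be chosen in
$$
\ll XD^{r-b}P^{\,r-b-d_1/2}
$$
ways.
The last block now joins two known vertices $m$ and $m'$.
Let $\rho$ be the product of $p_i/p_i'$ over this block.
Iterating \eqref{eq-step} gives $m'=\rho m+O(D^b/P)$, and so
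$$
\left|\rho-\frac{m'}m\right|\ll\frac{D^{b+1}}X .
$$
The denominator of $\rho$ is at most $(PD)^b$, so distinct values of $\rho$ are at least $(PD)^{-2b}$ apart.
Since $(PD)^{2b}D^{b+1}\leq X^{0.99}$, there are $O(1)$ possibilities for $\rho$.

We add to our list the primes which appear in the reduced fraction $\rho$.
Any other prime in the last block cancels from $\rho$, and so it occurs at least twice in that block.
There are at most $d_2$ such primes, and hence at most $d_2/2$ free steps.
The last block can therefore be completed in $O(D^bP^{d_2/2})$ ways.
As $d_2\leq d_1$, we conclude that
\begin{equation}\label{eq-all}
\#\{\text{closed walks}\}\ll XD^rP^{r-b}=X^{2.6121}.
\end{equation}

Inserting \eqref{eq-even} and \eqref{eq-all} in \eqref{eq-trace} gives $\EE\|M\|^r\ll X^{2.06}$.
Since $(PX^{-\delta})^r=X^{2.08}$, the lemma follows from Markov's inequality.
\end{proof}

With the same parameters, we define
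$$
W(n)=\sum_{p\in\mathcal P,\ p\mid n}|\lambda(p)|,\qquad S=\sum_{p\in\mathcal P}\frac{|\lambda(p)|}p .
$$

\begin{lemma}\label{lem-weighted}
For almost all $f$ the following holds for every power of two $X$ in $[\psi^{1/2},\sqrt k]$.
We have $S\geq1/3000$, and
$$
\sum_{\substack{X<n\leq X'\\ n\equiv a\bmod d}}s(n)s(n+h)W(n)W(n+h)\ll X^{1-\delta}
$$
for all $X'\leq2X$, all $d\leq X^{1/500}$ and all $a$.
\end{lemma}

\begin{proof}
We have $|\lambda(p)|\geq\frac12\lambda(p)^2=\frac12(1+\lambda(p^2))$, and $\sum_{p\in\mathcal P}1/p\to\log1.001$ as $X\to\infty$.
By \eqref{eq-petersson}, the sum $\sum_{p\in\mathcal P}\lambda(p^2)/p$ has mean square $O(1/P)$.
Thus $\PP(S<1/3000)\ll X^{-1/\gamma}$.

Next, $W(n)\ll1$ for $1\leq n\leq3X$, and $s(pm)|\lambda(p)|=\lambda(p)s(m)$ when $p\nmid m$.
Only $O(X/P)$ positive integers up to $3X$ are divisible by the square of a prime from $\mathcal P$.
So for any $\mathcal N\subset(X,2X]$,
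$$
\sum_{n\in\mathcal N}s(n)s(n+h)W(n)W(n+h)=\sum_{m,m'}M(m,m')s(m)s(m')+O(X/P)\ll\big(\|M\|+1\big)\frac XP .
$$
Let $K=\lfloor X^{1/500}\rfloor$.
We apply Lemma \ref{lem-norm} to each residue class of modulus at most $K$ in each of the intervals $(X,X+jX/K]$ with $1\leq j\leq K$.
There are at most $K^3$ such sets, so the required bound holds for all of them outside an event of probability $O(X^{-1/100})$.
Passing to a general endpoint $X'$ costs $O(X/K)$, which is acceptable.
Finally, the exceptional probabilities sum to $o(1)$ over the powers of two $X\geq\psi^{1/2}$, and we apply \eqref{eq-count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-signs} and Proposition \ref{prop-limit}]
Let $f$ be typical, and let $X$ be as in Lemma \ref{lem-weighted}.
Let $\Phi(n)$ be either $1$ or a fixed monomial in the $A(n+\nu)$.
In the second case we assume that $X\geq k^{1/5}$.
We claim that, uniformly for $X'\leq2X$,
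\begin{equation}\label{eq-claim}
\sum_{X<n\leq X'}s(n)s(n+h)\Phi(n)=o(X).
\end{equation}

Fix $T\geq1$.
For $1\leq j\leq T$, let $\mathcal P_j$, $W_j$ and $S_j$ correspond to $\gamma=100\cdot2^j$.
The sets $\mathcal P_j$ are disjoint.
Put
$$
\Omega(n)=\frac1T\sum_{j=1}^T\frac{W_j(n)W_j(n+h)}{S_j^2}.
$$
When $n$ runs over a full period, the $T$ summands are independent.
No prime of $\mathcal P_j$ divides both $n$ and $n+h$.
So each summand has mean $1+o(1)$, and its second moment is at most $(1+2/S_j)^2\leq6001^2$.
Expanding $(\Omega(n)-1)^2$ produces at most four primes in each term, all smaller than $X^{1/100}$.
Its mean over $(X,2X]$ thus differs by $o(1)$ from its mean over a period.
Therefore
$$
\frac1X\sum_{X<n\leq2X}(\Omega(n)-1)^2\leq\frac{6001^2}T+o(1).
$$
By Proposition \ref{prop-size}(b), the mean of $\Phi^2$ over $(X,2X]$ is bounded.
So inserting the factor $\Omega(n)$ changes the sum in \eqref{eq-claim} by $O(XT^{-1/2})+o(X)$, with an implied constant independent of $T$.
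Once this factor is inserted, the sum is $o(X)$ by Lemma \ref{lem-weighted}.
When $\Phi\neq1$ we use \eqref{eq-expand} here, and the power saving absorbs the loss $k^{o(1)}$.
As $T$ is arbitrary, \eqref{eq-claim} follows.

We now sum \eqref{eq-claim} over the powers of two between $\varepsilon L$ and $L$.
The remaining initial segment contributes $O(\varepsilon L)$, again by Proposition \ref{prop-size}(b) if $\Phi\neq1$.
Letting $\varepsilon\to0$ with $\Phi=1$ proves Theorem \ref{thm-signs}.
In the same way, for $k^{1/4}\leq L\leq\sqrt k$, every fixed $0<u\leq1$ and every fixed monomial $\Phi$, we get
\begin{equation}\label{eq-orth}
\sum_{n\leq uL}s(n)s(n+h)\Phi(n)=o(L).
\end{equation}

It remains to deduce Proposition \ref{prop-limit}.
By Proposition \ref{prop-size}(c) we may replace $G$ by $A$.
The resulting laws are tight, and we let $(U,g,\xi)$ be any subsequential limit.
Proposition \ref{prop-size}(b), applied to the intervals $[1,uL]$, shows that $g$ is a standard Gaussian vector independent of the uniform variable $U$.
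By part (a), $\xi=\pm1$ almost surely.
All moments of the $A(n+\nu)$ are bounded, so we may pass to the limit in \eqref{eq-orth}.
Hence $\xi$ is orthogonal to $\one_{U\leq u}$ times any polynomial in $g$.
These functions span a dense subspace of $L^2(U,g)$.
So $\xi$ has conditional mean zero given $(U,g)$, which means that it is a uniform sign independent of $(U,g)$.
\end{proof}

\section{Real zeros}

\subsection{Sketch of proof}
Near an index $n$, the numbers $\log|c(n+\nu)|$ are approximately
$$
\sigma G(n+\nu)-\frac{\kappa\nu^2}{2n^2},
$$
up to an affine function of $\nu$.
After division by $\sigma$, the Newton polygon of $f$ therefore looks like the hull of \eqref{eq-points} with $\tau=\kappa/(\sigma n^2)$.
Since $\sigma\to\infty$, almost all of its edges are isolated.
By Lemma \ref{lem-main} and the previous section, an edge contributes on average half a zero to each geodesic, whatever its length.
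So the proportion of real zeros is the density of edges.

\subsection{Proof of Theorems \ref{thm-gs} and \ref{thm-transition}}
Let $\theta_j(\tau)$ be the probability that $[0,j]$ is an edge of the upper convex hull of \eqref{eq-points}.
Up to a null set, this is the event that
\begin{equation}\label{eq-delta}
\Delta_\nu:=g_\nu-\Big(1-\frac\nu j\Big)g_0-\frac\nu jg_j-\frac\tau2\nu(\nu-j)<0\qquad\text{for all }\nu\neq0,j .
\end{equation}
We set $\theta_1(\infty)=\theta(\infty)=\Theta(\infty)=1$, and $\theta_j(\infty)=0$ for $j\geq2$.

\begin{lemma}\label{lem-hull}
For $0<\tau\leq\infty$ we have
$$
\sum_{j\geq1}\theta_j(\tau)=\theta(\tau),\qquad\sum_{j\geq1}j\,\theta_j(\tau)=1,\qquad\theta_1(\tau)>0 .
$$
The function $\Theta$ is continuous and non-decreasing on $(0,\infty]$.
It satisfies $0<\Theta(t)<1$ for finite $t$, and $\Theta(t)\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $\tau$ be finite.
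Almost surely $g_\nu=o(|\nu|)$ and no three of the points are collinear, so the vertices form a doubly infinite sequence.
Translating $\nu$ changes the parabola by an affine function, which does not affect the set of vertices.
This set is therefore stationary.
The first identity holds because every vertex is the left endpoint of one edge, and the second because $[0,1]$ lies in exactly one edge.
Given $g_0$ and $g_1$, the conditions \eqref{eq-delta} with $j=1$ are independent, each has positive probability, and their failure probabilities are summable.
So $\theta_1(\tau)>0$.

There is a vertex at $0$ if and only if, for some real $a$, we have $g_\nu-g_0-a\nu<\frac12\tau\nu^2$ for all $\nu\neq0$.
Hence $\theta$ is non-decreasing, and taking $a=0$ shows that $\theta(\tau)\to1$ as $\tau\to\infty$.
A vertex at $0$ forces $g_\nu+g_{-\nu}-2g_0<\tau\nu^2$ for all $\nu\geq1$.
This shows that $\theta(\tau)<1$, and that $\theta(\tau)\to0$ as $\tau\to0$.
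These properties pass to $\Theta$.
Its continuity at finite $t$ is visible from the formula $\Theta(t)=\frac12\sqrt t\int_t^\infty\theta(\tau)\tau^{-3/2}d\tau$.
\end{proof}

Let $\mathcal E_j$ be the set of $n$ for which $[n,n+j]$ is an isolated edge of $f$.

\begin{proposition}\label{prop-edges}
Consider a sequence of typical forms and of lengths $\psi\leq L\leq\sqrt k$, with $\kappa/(\sigma L^2)\to t\in(0,\infty]$.
Then for each fixed $j\geq1$,
$$
\frac1L\,\#\big(\mathcal E_j\cap[1,L]\big)\longrightarrow\int_0^1\theta_j(t/u^2)\,du,\qquad
\frac1L\sum_{n\in\mathcal E_j\cap[1,L]}s(n)s(n+j)\longrightarrow0 .
$$
\end{proposition}

\begin{proof}
If $t=\infty$, it suffices to show that all but $o(L)$ integers $n\leq L$ lie in $\mathcal E_1$.
The remaining assertions then follow from the disjointness of the sets $\mathcal E_j$ and from Theorem \ref{thm-signs}.
So in this case we take $j=1$.

By Proposition \ref{prop-size}(a) we may restrict to those $n$ for which
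\begin{equation}\label{eq-nottiny}
|\lambda(n)|,\ |\lambda(n+j)|\geq e^{-\log^2k}.
\end{equation}
For such $n$ we have
\begin{equation}\label{eq-height}
2\pi y_0=\frac\kappa j\log\Big(1+\frac jn\Big)+O(\log^2k),
\end{equation}
and in particular $y_0>1$.
For $\nu>-n$ we put
$$
C_\nu=\frac\nu j\log\Big(1+\frac jn\Big)-\log\Big(1+\frac\nu n\Big)
$$
and
$$
\Lambda_\nu=G(n+\nu)-\Big(1-\frac\nu j\Big)G(n)-\frac\nu jG(n+j)-\frac\kappa\sigma C_\nu .
$$
Condition \eqref{eq-isolated} then reads
\begin{equation}\label{eq-lambda}
\sum_{\nu>-n,\ \nu\neq0,j}e^{\sigma\Lambda_\nu+|\nu|}\leq\frac12 .
\end{equation}
Passing to subsequences, we may assume that we are in one of the following two cases.

\emph{The case $L<k^{1/4}$.}
Here $t=\infty$ and $j=1$.
The function $\nu\mapsto C_\nu$ is convex and vanishes at $0$ and $1$.
Also $C_2\geq(n+1)^{-2}$, and $C_{-1}\geq n^{-2}$ when $n\geq2$.
So $C_\nu\geq|\nu|/(2(n+1)^2)$ for $\nu\neq0,1$, which gives $\kappa C_\nu\gg|\nu|\sqrt k$.
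By \eqref{eq-nottiny} and the bound $|\lambda(m)|\leq m$, the other terms of $\sigma\Lambda_\nu$ add up to at most $O(|\nu|\log^2k)$.
Hence \eqref{eq-lambda} holds for large $k$.

\emph{The case $L\geq k^{1/4}$.}
We first dispose of large $|\nu|$.
Fix $\varepsilon>0$, and let $B\geq1$.
By Proposition \ref{prop-size}(c) and Chebyshev's inequality, for $1\leq|\nu|\leq\log^2k$ there are $O(L/(B\nu)^2)$ integers $n\leq L$ with $G(n+\nu)>B|\nu|$.
For larger $|\nu|$ there are none, because $|\lambda(m)|\leq m$ and $\mu\ll\ell\log\ell$.
Using also Proposition \ref{prop-limit}, we can fix $B$ so that, for large $k$, all but $\varepsilon L$ integers $n\leq L$ satisfy
$$
n\geq k^{1/5},\qquad|G(n)|,\ |G(n+j)|\leq B,\qquad G(n+\nu)\leq B|\nu|\quad(\nu\neq0).
$$
Since $x-\log(1+x)\geq\frac14\min(x^2,|x|)$ for $x>-1$, we have
$$
C_\nu\geq\frac{|\nu|}{4n^2}\big(\min(|\nu|,n)-2j\big).
$$
Let $J\geq4j$ be fixed.
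For the above $n$ and for $|\nu|>J$, it follows that
$$
\Lambda_\nu\leq\Big(4B-\frac{J\kappa}{8\sigma L^2}\Big)|\nu|\leq-|\nu|,
$$
provided that $J$ is large in terms of $B$ and $t$.
As $\sigma\to\infty$, these terms contribute $o(1)$ to \eqref{eq-lambda}.

For $|\nu|\leq J$ with $\nu\neq0,j$ we have $C_\nu\sim\nu(\nu-j)/(2n^2)$.
If $t=\infty$ and $j=1$, then Proposition \ref{prop-limit} shows that each such $\Lambda_\nu$ tends to $-\infty$ in probability.
So \eqref{eq-lambda} fails for at most $(\varepsilon+o(1))L$ integers, as required.

Now let $t$ be finite.
By Proposition \ref{prop-limit}, these $\Lambda_\nu$ converge jointly in distribution to the variables $\Delta_\nu$ of \eqref{eq-delta} with $\tau=t/U^2$, and $s(n)s(n+j)$ converges jointly with them to an independent uniform sign.
The $\Delta_\nu$ are almost surely non-zero, and $\sigma\to\infty$.
So apart from $(\varepsilon+o(1))L$ integers, \eqref{eq-lambda} holds if and only if $\Lambda_\nu<0$ for all $|\nu|\leq J$ with $\nu\neq0,j$.
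The density of this last event tends to the probability of the same event for the $\Delta_\nu$, and the sum of $s(n)s(n+j)$ over it is $o(L)$.
Letting $J\to\infty$ and then $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-transition}]
We use the typical forms associated with $\psi^{1/2}$ in place of $\psi$.
Take any sequence of such forms, with $k\to\infty$, and any heights $Y$ in the stated range.
Put $L=\kappa/(2\pi Y)$.
It suffices to prove the asymptotics along subsequences on which
$$
\frac{\kappa}{\sigma L^2}\sim\frac{8\pi^2Y^2}{k\sigma}\longrightarrow t\in(0,\infty].
$$
For each fixed $a>0$ we have $\psi^{1/2}\leq aL\leq\sqrt k$ when $k$ is large, so Proposition \ref{prop-edges} applies with $aL$ in place of $L$.

We begin with the total number of zeros.
Fix $0<a<a'$.
The number of elements of $\mathcal E_1$ in $(aL,a'L]$ is asymptotic to $L\int_a^{a'}\theta_1(t/u^2)\,du$, and this integral is positive.
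So some $n\in\mathcal E_1\cap(aL,a'L]$ also satisfies \eqref{eq-nottiny}.
By Lemma \ref{lem-main} and \eqref{eq-height},
$$
\Im z_n\sim\frac\kappa{2\pi n}=\frac Ln\,Y .
$$
For large $k$ this gives $N_f(Y)\geq aL$ if $a'<1$, and $N_f(Y)\leq a'L$ if $a>1$.
Hence $N_f(Y)\sim L\sim k/(4\pi Y)$.
Up to $o(L)$ zeros, we may therefore replace the zeros in $\mathcal F_Y$ by the $z_m$ with $m\leq L$.

Fix $\varepsilon>0$, and write $I_j=\int_0^1\theta_j(t/u^2)\,du$.
By Lemma \ref{lem-hull} we have $\sum_jI_j=\Theta(t)$ and $\sum_jjI_j=1$.
Choose $J$ with $\sum_{j>J}jI_j<\varepsilon$, and consider the isolated edges $[n,n+j]$ with $n\leq L$ and $j\leq J$.
By Lemma \ref{lem-main} and Proposition \ref{prop-edges}, they account for
$$
L\sum_{j\leq J}jI_j+o(L)\geq(1-\varepsilon+o(1))L
$$
distinct simple zeros $z_m$ with $m\leq L+J$.
So at most $(\varepsilon+o(1))L$ zeros are left over.
Among the zeros accounted for, the numbers with real part $0$ and with real part $\frac12$ are
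$$
\sum_{j\leq J}\ \sum_{n\in\mathcal E_j\cap[1,L]}\frac{1-s(n)s(n+j)}2
\qquad\text{and}\qquad
\sum_{j\leq J}\ \sum_{n\in\mathcal E_j\cap[1,L]}\frac{1-(-1)^js(n)s(n+j)}2 .
$$
By Proposition \ref{prop-edges}, both equal $\frac L2\sum_{j\leq J}I_j+o(L)$.
Letting $\varepsilon\to0$, we find that all but $o(L)$ of the zeros in $\mathcal F_Y$ are simple, and that
$$
N_f(Y;0)\sim N_f\left(Y;\tfrac12\right)\sim\tfrac12\Theta(t)L .
$$
Since $\Theta$ is continuous and positive on $(0,\infty]$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gs}]
For $Y\geq\sqrt{k\log k}$ we have $Y^2/(k\sigma)\geq\sigma^{-1}\log k\to\infty$.
The factor $\Theta$ in Theorem \ref{thm-transition} is therefore $1+o(1)$, uniformly in $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011), 29--98.

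\bibitem{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000), 1--39.

\bibitem{GS} A. Ghosh and P. Sarnak, \emph{Real zeros of holomorphic Hecke cusp forms}, J. Eur. Math. Soc. 14 (2012), 465--487; arXiv:1103.3262.

\bibitem{HR} H. A. Helfgott and M. Radziwi{\l\l}, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010), 1517--1528.

\bibitem{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000), 55--131.

\bibitem{Jaa} J. J\"a\"asaari, \emph{On the real zeroes of half-integral weight Hecke cusp forms, II}, arXiv:2601.15268.

\bibitem{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986), 223--225.

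\bibitem{Kim} N. Kimmel, \emph{Asymptotic zeros of Poincar\'e series}, arXiv:2401.06739.

\bibitem{LW} Y.-K. Lau and J. Wu, \emph{A density theorem on automorphic $L$-functions and some applications}, Trans. Amer. Math. Soc. 358 (2006), 441--472.

\bibitem{LMR} S. Lester, K. Matom\"aki and M. Radziwi{\l\l}, \emph{Small scale distribution of zeros and mass of modular forms}, J. Eur. Math. Soc. 20 (2018), 1595--1627; arXiv:1501.01292.

\bibitem{LRS} F. Luca, M. Radziwi{\l\l} and I. E. Shparlinski, \emph{On the typical size and cancellations among the coefficients of some modular forms}, Math. Proc. Cambridge Philos. Soc. 166 (2019), 173--189.

\bibitem{Mat} K. Matom\"aki, \emph{Real zeros of holomorphic Hecke cusp forms and sieving short intervals}, J. Eur. Math. Soc. 18 (2016), 123--146.

\bibitem{NT} J. Newton and J. A. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021), 1--116.

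\bibitem{OAI} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, September 2026.

\bibitem{Ram} D. Ramakrishnan, \emph{Recovering modular forms from squares}, appendix to \cite{DK}.

\bibitem{Rud} Z. Rudnick, \emph{On the asymptotic distribution of zeros of modular forms}, Int. Math. Res. Not. (2005), 2059--2074.

\bibitem{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

\bibitem{TZ} J. Thorner and A. Zaman, \emph{An unconditional $\mathrm{GL}_n$ large sieve}, Adv. Math. 378 (2021); arXiv:1906.07717.

\end{thebibliography}

\end{document}
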